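# THE WORST-CASE COMPLEXITY OF THE ANALYTIC CENTER CUTTING PLANE METHOD

Claude

*Autonomous unpublished manuscript*

This article determines how many cuts the analytic center cutting plane method can require. For a convex subset of the $p$-dimensional unit cube containing a ball of radius $\varepsilon=e^{-L}$, the logarithm of the worst-case number of cuts has exact order $\log p+\sqrt{L\min(p,L)}$, for every $p\ge2$. The method is therefore not polynomial, even in the plane, and it is exponential in $p$ when $L=p$. In dimension $O(L^2)$ we force $\varepsilon^{-1+o(1)}$ cuts, all supporting a fixed cube. We also show that periodically doubling the weight of new cuts makes the method polynomial.

**1. Introduction.** The analytic center cutting plane method [Sonnevend (1988), Goffin, Haurie and Vial (1992), Ye (1992)] is a standard procedure for finding a point in a convex set that is known through a separation oracle. It keeps a list of valid linear inequalities, queries the point that maximizes the product of their slacks, and appends the inequality returned by the oracle. It is simple and works well in decomposition and column generation; see Goffin and Vial (2002).

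Its worst-case guarantee is weak. Goffin, Luo and Ye (1996) proved that $O(p^2/\varepsilon^2)$ cuts suffice, up to logarithmic factors, when the set lies in $[0,1]^p$ and contains a ball of radius $\varepsilon$. Related bounds for minimization are due to Nesterov (1995) and Kiwiel (1997). Bounds polynomial in $p$ and $\log(1/\varepsilon)$ are available for modified methods. Atkinson and Vaidya (1995) use analytic centers but delete inequalities, while Vaidya (1996) and Lee, Sidford and Wong (2015) use other barriers; see also the survey of Mitchell (2003). Whether the original method is polynomial has, as far as we know, remained open.

The aim of this paper is to answer that question, in the negative, and to find the true order of growth. Our upper and lower bounds agree up to a constant factor in the exponent, for all $p\ge 2$ and all small $\varepsilon$. For fixed $p$ the worst case is $\exp\{\Theta(\sqrt{\log(1/\varepsilon)})\}$. This exceeds every power of $\log(1/\varepsilon)$, but it is also far below the known bound $\varepsilon^{-2}$.

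The approach has a parallel in empirical likelihood (EL) [Owen (1990, 2001)]. Hjort, McKeague and Van Keilegom (2009) analyze the EL statistic as the maximum of the concave function $2\sum_i\log(1+\lambda^{\mathrm t}X_i)$. They compare this function with a quadratic, under generic conditions that do not require independent observations. The analytic center maximizes a function of the same form, with one new observation for each cut. We track the value of the maximum and never compute the path of the centers. A one-sided quadratic comparison shows that the maximum must fall quickly, which gives the upper bounds. Concavity and the EL weights show that it cannot fall too quickly, which gives the lower bounds.

Section 2 states the results and two general inequalities. Section 3 applies the first inequality to construct slow oracles, and Section 4 applies the second to obtain upper bounds. Section 5 lists the questions that remain. The two inequalities are proved in the Appendix.

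**2. Analytic centers and empirical likelihood.** We begin with the setting. Throughout, $p\ge2$, $0<\varepsilon\le1/20$ and $L=\log(1/\varepsilon)$. The coordinate vectors are $e_1,\dots,e_p$, and $C$ denotes absolute constants. The target $\mathcal T\subset[0,1]^p$ is convex and contains a Euclidean ball of radius $\varepsilon$.

Let $s_1,\dots,s_{2p}$ be the affine functions $x_j$ and $1-x_j$, $j\le p$. Given $s_1,\dots,s_n$, define

$$P_n=\{x: s_i(x)\ge0,\ i\le n\},\qquad F_n(x)=\sum_{i=1}^n\log s_i(x),\qquad \Phi_n=\max_{P_n}F_n .$$

The maximizer $c_n$ is the analytic center. To cover approximate centers, we allow the method to query any point $q_n$ with

$$F_n(q_n)\ge\Phi_n-1.\tag{1}$$

If $q_n\in\mathcal T$, it stops. Otherwise the oracle supplies a *cut*, that is, a nonconstant affine function $s_{n+1}$ with $s_{n+1}(q_n)=0$ and $s_{n+1}\ge0$ on $\mathcal T$. Multiplying an $s_i$ by a positive constant has no effect on the method. Let $N(p,\varepsilon)$ be the largest possible number of cuts.

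For $y$ in the interior of $P_n$, put $X_i=\nabla s_i/s_i(y)$. Then

$$F_n(y+\lambda)-F_n(y)=\sum_{i=1}^n\log(1+\lambda^{\mathrm t}X_i).$$

Thus $\Phi_n-F_n(y)$ is minus the log-EL ratio for the hypothesis that the $X_i$ have mean zero. The optimal EL weights are $s_i(y)/\{ns_i(c_n)\}$, and the fact that they sum to one reads

$$\sum_{i=1}^n\frac{s_i(x)}{s_i(c_n)}=n\qquad\text{for all }x.\tag{2}$$

To check (2) directly, note that its left side is affine with gradient $\nabla F_n(c_n)=0$. With $\psi(t)=t-\log(1+t)\ge0$, it follows that

$$\Phi_n-F_n(x)=\sum_{i=1}^n\psi\Big(\frac{s_i(x)}{s_i(c_n)}-1\Big)\tag{3}$$

in the interior of $P_n$. Since $\psi(-6/7)>1$, relations (1)–(3) give

$$\max_{P_n}s_i\le n\,s_i(c_n)\le 7n\,s_i(q_n),\qquad i\le n.\tag{4}$$

2.1. *Main results.* Write $H=\sqrt{L\min(p,L)}$.

THEOREM 2.1. *For all $p\ge2$ and $\varepsilon\le1/20$,*

$$\max\{p,\ e^{H/50}/120\}\le N(p,\varepsilon)\le\exp\{C(\log p+H)\}.$$

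*Hence $\log N(p,\varepsilon)$ has exact order $\log p+H$. The lower bound holds for every query rule satisfying* (1), *including the use of exact centers.*

For $\varepsilon=e^{-p}$ and $p\ge3$, the method can thus need $e^{p/50}/120$ cuts. In somewhat higher dimension the lower bound can be made almost linear in $1/\varepsilon$.

THEOREM 2.2. *Let $r\ge4$ be an integer, and suppose $(2\varepsilon)^{-1/r}\ge768$ and $p\ge2r^2L$. For $\mathcal T=[0,2\varepsilon]^p$ and every query rule satisfying* (1), *an oracle can force at least*

$$\lfloor(2\varepsilon)^{-1+3/r}\rfloor-2p$$

*cuts, each of which defines a supporting hyperplane of $\mathcal T$.*

Taking $r=\lfloor\sqrt L\rfloor$ and $p=\lceil2L^2\rceil$ gives $\varepsilon^{-1}e^{-O(\sqrt L)}$ cuts as $\varepsilon\to0$.

For the last result we attach weights $\omega_i>0$ and take $F_n=\sum_{i\le n}\omega_i\log s_i$. Give the first $2p$ inequalities weight one. Divide the cuts into consecutive groups of size $K$, numbered $j=0,1,\dots$, and give group $j$ the weight $2^j$. While group $j$ is being generated, the tolerance $1$ in (1) may be replaced by $2^j$.

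THEOREM 2.3. *There is an absolute constant $C_0$ such that, with $K=\lceil C_0p^{10}\rceil$, the weighted method stops after at most $Cp^{11}\log(p/\varepsilon)$ cuts.*

2.2. *Two general inequalities.* The first concerns the unweighted method. Consider times $n_0\le n_1\le M$, and put $k=n_1-n_0$. We use the following conditions, for constants $B,\eta>0$:

(A1) $\max_{P_{i-1}}s_i\ge1$ for $n_0<i\le n_1$.

(A2) $s_i(q_{n_1})\le B$ for $n_0<i\le n_1$.

(A3) At least $m$ indices $i\le n_0$ satisfy $s_i(q_{n_1})\le\eta\max_{P_{n_0}}s_i$.

The first two fix the scale of the new cuts. The third says that the query has come close to $m$ old hyperplanes at once.

PROPOSITION 2.1. *Under* (A1), $\Phi_{n_1}\ge\Phi_{n_0}-k\log(8M)$. *Under* (A1)–(A3),

$$k\log(8MB)+1\ge m\log\frac1{eM\eta}.$$

For the second inequality, let $\operatorname{osc}_Ps=\max_Ps-\min_Ps$ and

$$\kappa(K)=\Big\{\frac K{162\,p\log(1+K)}\Big\}^{1/4}.$$

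PROPOSITION 2.2. *Suppose the first $n_0$ inequalities have positive weights of total at most $K$. Suppose the next $K$ cuts have weight one and are made at queries satisfying* (1) *for the weighted $F_n$. Put $P=P_{n_0}$ and $P'=P_{n_0+K}$. Then every interior point $y$ of $P'$ satisfies*

$$R(y):=1+\max_{i\le n_0+K}\frac{\operatorname{osc}_Ps_i}{s_i(y)}\ge\kappa(K).$$

*If $\kappa(K)>1$, then also*

$$\operatorname{vol}P'\le\frac{p(p+1)}{\kappa(K)-1}\operatorname{vol}P.$$

2.3. *Remarks.* We next explain the mechanism and its relation to earlier work.

REMARK 2.1. By Proposition 2.1, moving the query a factor $M^{-C}$ closer to $m$ old hyperplanes takes at least $2m$ cuts. Our oracles choose these cuts through a common flat of codimension two. Once the polytope has become thin, the new hyperplanes nearly coincide on it. The next stage then moves the query toward them, and the count doubles again.

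REMARK 2.2. It is well known that redundant inequalities displace the analytic center. Deza, Nematollahi and Terlaky (2008) use exponentially many of them to bend the central path of a linear program, but those inequalities are part of the input. Here the method starts from the $2p$ facets of a cube, and every further hyperplane must pass through one of its own queries.

REMARK 2.3. Bounding the increments of $\Phi_n$ through a determinant is the technique of Nesterov (1995) and Goffin, Luo and Ye (1996). Proposition 2.2 gives it an affine invariant form that can be restarted from any polytope. Identity (2) is classical both for analytic centers and for EL. The two-sided quadratic approximation of Hjort, McKeague and Van Keilegom (2009) needs every $\lambda^{\mathrm t}X_i$ to be negligible. That fails here, so we expand at the maximizer and keep only one side.

REMARK 2.4. No point is queried twice, because $q_n$ is not interior to any later polytope. For a deterministic query rule, the answers constructed below therefore define an oracle that depends on the query point alone. We may also replace the target by a ball of radius $\varepsilon/2$ in its interior, and then every cut separates strictly.

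**3. Oracles that force many cuts.** This section proves Theorem 2.2 and the lower bound in Theorem 2.1. We write $q$ for the current query and $q^{(j)}$ for its $j$th coordinate.

3.1. *One cut per coordinate.* Take $\mathcal T=[0,2\varepsilon]^p$, and let the $j$th cut be $q^{(j)}-x_j$. The function $F_n$ is a sum of functions of single coordinates, and coordinate $j$ has not yet been cut. So (1) gives $q^{(j)}(1-q^{(j)})\ge1/(4e)$, whence $q^{(j)}>1/10\ge2\varepsilon$. The cut is therefore valid and $q\notin\mathcal T$. This forces $p$ cuts.

3.2. *Shrinking boxes.* Fix an integer $M\ge120$, and put $\delta=M^{-10}$ and $J=\lceil\log_2M\rceil$. The oracle works in $J$ stages and keeps side lengths $\ell_1,\dots,\ell_p$, initially equal to one. In stage $j$, let $u,v\in\{1,\dots,p\}$ satisfy $u\equiv j$ and $v\equiv j+1$ modulo $p$. Put

$$w=x_u/\ell_u,\qquad z=x_v/\ell_v.$$

If $w(q)>2\delta^2$, the oracle returns

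$$s=z-\beta(w-\delta^2),\qquad\beta=\frac{z(q)}{w(q)-\delta^2}>0.\tag{5}$$

If $w(q)\le2\delta^2$, the stage ends, $\ell_u$ is replaced by $\delta^2\ell_u$, and the same query is passed to the next stage.

The target is the box $\prod_i[0,\ell_i]$ formed with the side lengths after all $J$ stages. These lengths do not depend on the queries. The cut (5) vanishes at $q$ and is nonnegative wherever $z\ge0$ and $w\le\delta^2$. So it is valid, and $q\notin\mathcal T$.

We claim that $n$ reaches $M$ before the last stage ends. Suppose instead that all stages end with $n<M$. At the start of each stage,

$$\prod_i[0,\ell_i]\subset P_n\subset\prod_i[0,14M\ell_i].\tag{6}$$

Indeed, the left inclusion is restored at the end of a stage, because (5) is nonnegative on the shortened box. The right inclusion is restored by (4), applied to $x_u$ at the query that ends the stage.

Let a stage start at time $n_0$, and let $n_1$ be the first time in that stage at which $w(q)\le\delta$. Call the $k=n_1-n_0$ cuts made in between the *early* cuts of the stage. An early cut has $w(q)>\delta$ and $z(q)\le14M$, so $\beta\le28M/\delta$. Consequently

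$$s\le z+28M\delta\ \text{ on }[0,1]^p,\qquad s(\ell_ve_v)\ge1.\tag{7}$$

We now check the conditions of Proposition 2.1. The point $\ell_ve_v$ stays in the polytope throughout the stage, so (7) gives (A1). By (6) and (7), condition (A2) holds with $B=15M$.

For (A3), use the $m$ early cuts of the preceding stage. The variable $z$ of that stage is the variable $w$ of the present one. By (7), each of these cuts is at most $29M\delta$ at $q_{n_1}$. Each is at least one at the point $\ell_ue_u$, which lies in $P_{n_0}$. So (A3) holds with $\eta=29M\delta$. In the first stage it holds with the same $\eta$ and $m=1$, using the inequality $x_1\ge0$.

Proposition 2.1 now yields

$$k\log(120M^2)+1\ge m\log\{M^8/(29e)\}.$$

Since $M\ge120$, this gives $3k\log M+1\ge7m\log M$, and hence $k\ge2m$. Stage $j$ therefore has at least $2^j$ early cuts. For $j=J$ this contradicts $n<M$, and the claim is proved.

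The oracle thus forces $M-2p$ cuts. Every side of $\mathcal T$ has length at least $M^{-20\lceil J/p\rceil}$, so $\mathcal T$ contains a ball of radius $\varepsilon$ provided

$$20\lceil J/p\rceil\log M\le L-\log2.\tag{8}$$

Take $M=\lfloor e^{H/50}\rfloor$. If $M<120$, the lower bound of Theorem 2.1 follows from Section 3.1. Otherwise $J\le2\log M$, and the left side of (8) is at most

$$\frac{40H^2}{2500p}+\frac{20H}{50}\le\frac L2\le L-\log 2.$$

Together with Section 3.1, this forces $\max(p,M-2p)\ge M/3$ cuts. The lower bound of Theorem 2.1 follows.

3.3. *Supporting hyperplanes of a fixed cube.* Under the hypotheses of Theorem 2.2, put

$$h=2\varepsilon,\qquad b=h^{-1/r}\ge768,\qquad M=\lfloor b^{r-3}\rfloor.$$

There are $p-1$ stages. In stage $j$ the oracle returns

$$s=x_{j+1}-\beta(x_j-h),\qquad\beta=\frac{q^{(j+1)}}{q^{(j)}-h}.\tag{9}$$

The stage ends after its first cut with $\beta\ge b$. We call that cut *terminal* and the others *ordinary*.

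These answers are valid as long as $n<M$. Before the terminal cut of stage $j$, the point $e_j/b+e_{j+1}$ lies in $P_n$. So (4) gives

$$q^{(j)}\ge\frac1{7Mb}\ge\frac{hb^2}7\ge2h.$$

Thus $q\notin\mathcal T$ and $0<\beta\le1/h$. The function (9) is nonnegative on $\mathcal T$ and vanishes on its face $\{x_j=h,\ x_{j+1}=0\}$. It is also at most $2$ on the unit cube.

Suppose that all stages end with $n<M$. Let $m_j\ge j$ be the number of cuts made in stages $1,\dots,j$, and let $n=2p+m_j$. During each stage $i$ the point $e_{i+1}$ is feasible, and the cuts of that stage are at least one there. So (A1) holds. Since $\Phi_{2p}=-2p\log2$, Proposition 2.1 gives

$$\Phi_n\ge-2p\log2-m_j\log(8M).\tag{10}$$

On the other hand, the terminal cuts imply $x_i\le h+x_{i+1}/b$ on $P_n$ for all $i\le j$. Iterating, we get $x_{i+1}\le2h+b^{-(j-i)}$. The ordinary cuts of stage $i$, and the function $x_{i+1}$ itself, are therefore bounded on $P_n$ by

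$$x_{i+1}+bh\le3b^{-\min(j-i,\,r-1)}.$$

The number of these functions for stage $i$ equals the number of cuts made in that stage. The $j$ terminal cuts are at most $2$, and the remaining facet functions are at most $1$. Hence, for $j\ge r$,

$$\Phi_n\le m_j\log6-(r-1)\,m_{j-r+1}\log b.\tag{11}$$

If also $j\ge p/2$, then $2p\log2\le m_j\log16$. Combining (10) and (11),

$$(r-1)\,m_{j-r+1}\log b\le m_j\log(768M)\le(r-2)\,m_j\log b.$$

So, from stage $\lceil p/2\rceil$ onward, $m_j$ grows by a factor of at least $(r-1)/(r-2)\ge e^{1/(r-1)}$ every $r-1$ stages. Since $p\ge2r^2L$, the number of complete periods is at least

$$\frac{p-3}{2(r-1)}-1\ge(r-1)L.$$

Thus $m_{p-1}\ge e^L>M$, a contradiction. It follows that $n$ reaches $M$, which proves Theorem 2.2.

**4. Upper bounds.** This section applies Proposition 2.2. We use two elementary facts. First, every $P_n$ contains a ball of radius $\varepsilon$, and hence a cube of side $2\varepsilon/\sqrt p$, so

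$$\log\operatorname{vol}P_n\ge-p(L+\log p).\tag{12}$$

Second, $\log(1+K)\le CK^{1/20}$, so

$$\kappa(K)\ge C^{-1}p^{-1/4}K^{19/80}.\tag{13}$$

4.1. *Equal weights.* Suppose the method makes $K\ge2p$ cuts. Apply Proposition 2.2 with $n_0=2p$, taking for $y$ the center of the ball in $\mathcal T$. Then $s_i(y)\ge\varepsilon\|\nabla s_i\|$ and $\operatorname{osc}_Ps_i\le\sqrt p\,\|\nabla s_i\|$. Hence $\kappa(K)\le1+\sqrt p/\varepsilon$, and (13) gives $\log K\le C(\log p+L)$. This is the upper bound of Theorem 2.1 when $p\ge L$.

Now let $p<L$. By (13), there is an integer $n_*$ with $2p\le n_*\le Cp^{20}$ such that $\kappa(n)\ge3p^2n^{1/8}$ for all $n\ge n_*$. Proposition 2.2, with $n_0=K=n$, then gives

$$\operatorname{vol}P_{2n}\le n^{-1/8}\operatorname{vol}P_n,\qquad n\ge n_*,$$

whenever $P_{2n}$ is reached. If the number of inequalities reaches $2^Jn_*$, the volume is therefore at most $2^{-J(J-1)/16}$. By (12),

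$$J(J-1)\le Cp(L+\log p)\le CH^2.$$

So the number of cuts is at most $n_*e^{CH}$. This completes the proof of Theorem 2.1.

4.2. *Doubling weights.* By (13), we can choose $C_0\ge2$ so that $K=\lceil C_0p^{10}\rceil$ satisfies $\kappa(K)\ge1+2p(p+1)$ for all $p$. The inequalities preceding group $j$ have total weight

$$2p+(2^j-1)K\le2^jK.$$

After all weights are divided by $2^j$, Proposition 2.2 applies to group $j$. Each complete group therefore reduces the volume by at least half. By (12), there are at most $p(L+\log p)/\log2$ complete groups, which proves Theorem 2.3.

**5. Concluding remarks.**

5.1. *The exponent in high dimension.* Theorem 2.1 does not identify the constants in the exponent. When $p$ is a fixed power of $L$ and at least $2L^2$, Theorem 2.2 and the bound of Goffin, Luo and Ye (1996) place the worst case between $\varepsilon^{-1+o(1)}$ and $\varepsilon^{-2-o(1)}$. We do not know the correct power.

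5.2. *Minimization.* Our lower bounds concern general separation oracles, and so also apply to optimization over a set given by such an oracle. They do not cover the narrower problem in which every cut comes from a subgradient of one Lipschitz convex function and accuracy is measured by function values. That case is left open.

5.3. *Modified methods.* Theorems 2.1 and 2.3 show that the original method must be changed to become polynomial, and that reweighting is enough. Theorem 2.3 counts oracle calls only. We have not optimized its power of $p$, which is much larger than in Atkinson and Vaidya (1995) or Vaidya (1996).

## APPENDIX

It remains to prove the two inequalities of Section 2.2.

PROOF OF PROPOSITION 2.1. Let $n_0<i\le n_1$, and choose $y\in P_{i-1}$ with $s_i(y)\ge1$. Consider the point

$$x=(1-1/i)\,q_{i-1}+y/i.$$

Each of the first $i-1$ slacks at $x$ is at least $1-1/i$ times its value at $q_{i-1}$. Also $s_i(x)\ge1/i\ge1/M$. Using (1) and $(1-1/i)^{i-1}\ge1/e$, we get

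$$\Phi_i\ge F_i(x)\ge\Phi_{i-1}-2-\log M\ge\Phi_{i-1}-\log(8M).$$

Summing over $i$ proves the first assertion.

For the second, put $\rho_i=s_i(q_{n_1})/s_i(c_{n_0})$. For the $m$ indices in (A3), inequality (4) gives $\rho_i\le M\eta$. For these indices,

$$\psi(\rho_i-1)\ge-1-\log\rho_i\ge\log\frac1{eM\eta}.$$

All other terms of (3), taken at time $n_0$ and at the point $q_{n_1}$, are nonnegative. By (1) and (A2),

$$\Phi_{n_1}-1\le F_{n_1}(q_{n_1})\le\Phi_{n_0}-m\log\frac1{eM\eta}+k\log B.$$

Comparison with the first assertion finishes the proof. □

PROOF OF PROPOSITION 2.2. Write $R=R(y)$ and $n_1=n_0+K$. Scale every $s_i$ so that $s_i(y)=1$. Then $s_i(y+\lambda)=1+\lambda^{\mathrm t}X_i$, and on $P$ both $s_i$ and its oscillation are at most $R$. In particular,

$$\Phi_{n_0}\le K\log R,\qquad\Phi_{n_1}\ge0.\tag{14}$$

For $n_0\le n\le n_1$, define

$$V_n=\frac1K\sum_{n_0<i\le n_1}X_iX_i^{\mathrm t}+\sum_{n_0<i\le n}X_iX_i^{\mathrm t}.$$

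These matrices are positive definite on the span of $X_{n_0+1},\dots,X_{n_1}$. Inverses and determinants below are taken on that span. For $n<n_1$, let $u_n=X_{n+1}^{\mathrm t}V_n^{-1}X_{n+1}>0$.

Fix $n_0\le n<n_1$. For $x$ in the interior of $P_n$, put

$$t_i=\frac{s_i(x)}{s_i(c_n)}-1,\qquad\tau=\tau(x)=\Big(\sum_{n_0<i\le n}t_i^2\Big)^{1/2}.$$

Stationarity at $c_n$ gives $\sum_{i\le n}\omega_it_i=0$. Moreover, for $-1<t\le\tau$,

$$\psi(t)=\int_0^t\frac{a}{1+a}\,da\ge\frac{t^2}{2(1+\tau)}.$$

Discarding the nonnegative terms with $i\le n_0$, we obtain the quadratic comparison

$$\Phi_n-F_n(x)=\sum_{i\le n}\omega_i\psi(t_i)\ge\frac{\tau^2}{2(1+\tau)}\ge\frac{\tau-1}2.\tag{15}$$

In particular, (1) implies $\tau(q_n)\le3$.

Next, $|X_i^{\mathrm t}(x-c_n)|\le R$ for all $i\le n_1$. For $n_0<i\le n$ the same quantity equals $s_i(c_n)|t_i|$, which is at most $R|t_i|$. Therefore

$$\{(x-c_n)^{\mathrm t}V_n(x-c_n)\}^{1/2}\le R\{1+\tau(x)\}.$$

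Apply this at both $x$ and $q_n$. The triangle and Cauchy–Schwarz inequalities give

$$s_{n+1}(x)=X_{n+1}^{\mathrm t}(x-q_n)\le R\sqrt{u_n}\,\{\tau(x)+5\}.$$

For $\tau\ge0$ we have $\log(\tau+5)-(\tau-1)/2\le\log5+1/2<\log9$. Combining these bounds with (15),

$$\Phi_{n+1}\le\Phi_n+\log(9R\sqrt{u_n}).\tag{16}$$

Now $\det V_{n+1}=(1+u_n)\det V_n$ and $V_{n_1}=(1+K)V_{n_0}$. Thus the average of $\log(1+u_n)$ over $n_0\le n<n_1$ is at most

$$\nu=p\log(1+K)/K.$$

If $\nu>1$, then $\kappa(K)<1\le R$ and the first assertion holds. Suppose $\nu\le1$. The function $a\mapsto\log(e^a-1)$ is increasing and concave on $(0,\infty)$. So the average of $\log u_n$ is at most $\log(e^\nu-1)\le\log(2\nu)$. Summing (16) and using (14), we find

$$0\le K\log R+K\log(9R)+\tfrac12K\log(2\nu).$$

This says that $162\nu R^4\ge1$, which is the first assertion.

For the second, take $y$ to be the centroid of $P'$, and let $i$ attain the maximum in $R(y)$. Then $\operatorname{osc}_Ps_i=R-1$. By the Minkowski–Radon inequality, the width of a convex body in $\mathbb R^p$ in a given direction is at most $p+1$ times the distance from its centroid to either supporting hyperplane with that normal. Since $s_i\ge0$ on $P'$ and $s_i(y)=1$, it follows that $\operatorname{osc}_{P'}s_i\le p+1$.

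Let $A$ be the largest $(p-1)$-dimensional volume of a section of $P$ by a level set of $s_i$. The polytope $P$ contains the two cones that join this section to a maximizer and a minimizer of $s_i$. Hence

$$\operatorname{vol}P\ge\frac{A(R-1)}{p\|X_i\|},\qquad\operatorname{vol}P'\le\frac{A(p+1)}{\|X_i\|}.$$

Dividing, and using $R\ge\kappa(K)$, completes the proof. □
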